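\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[titletoc,title]{appendix}
\usepackage[totalwidth=480pt, totalheight=680pt]{geometry}

\title{The Rouquier Dimension of Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\uO}{\underline{\Omega}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\ta}{\widetilde{\alpha}}
\DeclareMathOperator{\Rdim}{Rdim}
\DeclareMathOperator{\lct}{lct}
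\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Sg}{Sg}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a complete intersection of dimension $d$ and codimension $c$ in a smooth complex quasi-projective variety, with arbitrary singularities and log canonical threshold $\lambda$. We show that the Rouquier dimension of $D^b_{coh}(X)$ lies between $d+2(c-\lambda)-1$ and $d+2(c-\lambda)$. This determines it whenever $2\lambda$ is not an integer, and shows that Orlov's equality $\Rdim X=\dim X$ holds for $\lambda>c-\frac12$ and fails for $\lambda<c-\frac12$. Both bounds come from one construction, which uses the $K$-theory of nilpotent endomorphisms to realize certain Hochschild classes as traces.
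\end{abstract}

\section{Introduction}

This paper shows that the Rouquier dimension of a complete intersection is governed by its log canonical threshold. Let $Y$ be a smooth connected quasi-projective variety over $\C$, and let $X\neq\emptyset$ be the zero scheme of a regular section of a vector bundle of rank $c\geq1$ on $Y$. The scheme $X$ may be projective, may be non-reduced, and may have non-isolated singularities. Put
$$
d=\dim X,\qquad \lambda=\lct(Y,X)\in(0,c],\qquad \gamma=d+2(c-\lambda).
$$
Write $\Rdim X$ for the least $r$ such that $D^b_{coh}(X)=\langle G\rangle_{r+1}$ for some object $G$. Theorems \ref{thm-upper} and \ref{thm-lower} say that
$$
\gamma-1\ \leq\ \Rdim X\ \leq\ \gamma .
$$
So $\Rdim X=\lfloor\gamma\rfloor$ unless $2\lambda$ is an integer. One always has $\Rdim X\geq d$, by \cite[Proposition 7.17]{Rou} in the reduced case and \cite{Mif} in general. Therefore $\Rdim X=d$ if $\lambda>c-\frac12$, for instance if $X$ is log canonical, while $\Rdim X>d$ if $\lambda<c-\frac12$. When $2\lambda$ is an integer and $\lambda<c$, we do not decide between $\gamma-1$ and $\gamma$.

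Orlov conjectured that $\Rdim X=\dim X$ for smooth quasi-projective $X$ and proved it for curves \cite{Orl09}. The literature contains proofs for toric varieties \cite{FH,HHL}, rational surfaces \cite{Glu} and regular quasi-affine schemes \cite{Ola}, among others. Our starting point is \cite{Ola}, where Olander shows that $d$ cones always suffice on a regular quasi-projective scheme if infinitely many generators are allowed, and singles out the passage to one generator as the real difficulty. Smooth complex $X$ have $\lambda=c$ and so fall under our formula, but our subject is the correction term $2(c-\lambda)$. For singular $X$ the dimension is finite \cite{Rou}, and it is bounded by that of a resolution for derived splinters \cite{LO}. For complete intersection local rings it is at least the codimension minus one \cite{BIKO}. For isolated singularities there are upper bounds in terms of Loewy lengths \cite{BFK,DT}. These grow with the degrees of the equations, whereas our bound is at most $d+2c-1$. A link between generation and the Hodge spectrum of a singularity has long been expected; see \cite{BFK,IKP}.

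The proof has three ingredients. First, the derived category of $X$, made periodic, is the singularity category of a hypersurface $H$ whose minimal exponent we can read off from $\lambda$. Second, Proposition \ref{prop-trace} says that Hochschild classes coming from the Du Bois complex of $H$ are traces of endomorphisms of actual objects. It rests on the description of Bass' $NK$-groups by Corti\~nas, Haesemeyer, Walker and Weibel \cite{CHWW}. Third, we apply this twice. Higher rationality of $H$ gives a class whose realization makes the identity functor a retract of a functor passing through an affine space, and there the ghost lemma applies as in \cite{Ola}. Failure of a higher Du Bois condition gives a class whose realization is an object with a nonzero product of Kodaira--Spencer maps. The use of the diagonal for upper bounds goes back to \cite{Rou}, and the use of families of objects for lower bounds to \cite{Opp}.

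\section{Proofs of the Theorems}

A \emph{category} is a small idempotent complete stable $\Q$-linear $\infty$-category. Tensor products and Hochschild homology are taken over $\Q$ unless marked otherwise, even for complex varieties. We abbreviate $D^b_{coh}$ to $D^b$, and recall that in characteristic zero it commutes with products of schemes and with extension of the ground field \cite{Gai}. We write $\Sg(H)$ for the idempotent completion of $D^b(H)/\Perf(H)$. A subscript denotes a support condition. A map is a \emph{$G$-ghost} if $\Hom(G[i],-)$ kills it for all $i$.

If $\cC$ is linear over a scheme $Y$ and $L$ is a line bundle on $Y$, then $\HH(\cC;L)$ denotes Hochschild homology with coefficients in the functor $-\otimes L$. A map $\mu\colon M\to M\otimes L[i]$ has a trace $\tr\mu\in\HH_{-i}(\cC;L)$. If $\cC$ is smooth, with inverse dualizing bimodule $\cC^!$, then $\HH(\cC;N)=\RHom(\cC^!,N)$ for every bimodule $N$. We call a class in $\HH_j(\cC;L)$ \emph{nondegenerate} if the corresponding map $\cC^![j]\to L$ is an isomorphism. For $L=\cO$ this is a weak left Calabi--Yau structure in the sense of \cite{BD}.

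For $Z$ quasi-projective over $\Q$, the category $D^b(Z)$ is smooth. The identity functor has kernel $\Delta_*\omega_Z^\bullet$ and the inverse dualizing bimodule has kernel $\Delta_*\cO_Z$. Putting $\cA_Z=L\Delta^*\Delta_*\cO_Z$, we have
\begin{equation}\label{eq-BM}
\HH(D^b(Z);L)=\RHom_{Z\times Z}(\Delta_*\cO_Z,\Delta_*(\omega^\bullet_Z\otimes L))=\RHom_Z(\cA_Z,\omega_Z^\bullet\otimes L).
\end{equation}
Pushforward along a proper map $\pi\colon Z'\to Z$ is Grothendieck dual to the natural map $\cA_Z\to R\pi_*\cA_{Z'}$ \cite{BZN,Pre}.

Two auxiliary categories will appear. The first is $\cD_j=\Perf_0(\mathbf{A}^j_\Q)$, the complexes supported at the origin. The second is $\Perf\Lambda$, where $\Lambda=\Q\langle\theta,\theta^{-1}\rangle$ is the associative Laurent algebra on a generator of cohomological degree $1$ or $2$. We write $\cC\otimes\Lambda$ for $\cC\otimes\Perf\Lambda$. The two-term resolution of the diagonal of $\Lambda$ shows that $\HH_*(\Lambda)$ has as a basis the classes $\theta^i$ and $\theta^{i-1}d\theta$. Here $i$ runs over all integers if $\theta$ is even, and over the odd integers if $\theta$ is odd. By the K\"unneth formula a class in $\HH(\cC\otimes\Lambda;L)$ can be written uniquely as
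$$
\sum_i b_i\,\theta^i+\sum_i a_i\,\theta^{i-1}d\theta,\qquad a_i,b_i\in\HH_*(\cC;L).
$$
We call the $a_i$ its \emph{$d\theta$-coefficients}.

Now let $X\subset Y$ be the zero scheme of a regular section $s$ of a bundle $E$ of rank $c$, with $Y$ smooth over a field of characteristic zero. The section $s$ defines a function $W$ on the total space of $E^\vee$ which is linear on the fibres. For $m\geq0$ let $q_m=z_1z_2+z_3z_4+\cdots$, with last term $z_m^2$ if $m$ is odd, and put
$$
H=H_m=\{W+q_m=0\}\subset \mathrm{Tot}(E^\vee)\times\mathbf{A}^m .
$$
Then $\dim H=\dim X+2c+m-1$. If $L=(\omega_Y\otimes\det E)^{-1}$, both $\omega_X$ and $\omega_H$ are pullbacks of $L^{-1}$. The first lemma collects known facts. We write $\ta$ for the minimal exponent of a hypersurface.

\begin{lemma}\label{lem-H}
Let $\theta$ have degree $2$ if $m$ is even and degree $1$ if $m$ is odd.
\begin{enumerate}
\item[(1)] There is a $Y$-linear equivalence $\Sg(H)\simeq D^b(X)\otimes\Lambda$.
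\item[(2)] If $x\in X$ is a rational point and $o=(x,0,0)\in H$, it restricts to $\Sg_o(H)\simeq\Perf_x(X)\otimes\Lambda$.
\item[(3)] Over $\C$ we have $\ta(H)=\lambda+m/2$, and this minimum is attained at a point of the form $(x,0,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{Isik,Shi}, $D^b(X)$ is the category of $\mathbf{G}_m$-equivariant matrix factorizations of $W$. The twist by the weight one character is the shift $[2]$, and the structure sheaf of the zero section corresponds to $\cO_X$. Forgetting equivariance tensors the morphism complexes with $\Lambda$, and the image generates. This is (1) for $m=0$. The general case follows from the Thom--Sebastiani theorem \cite{Pre}, since matrix factorizations of $q_m$ form $\Perf\Lambda$.

The category $\Sg_o(H)$ is generated by the residue field \cite{Orl11}. It corresponds to $k(x)\otimes^{L}_{\cO_Y}\cO_X$, which generates $\Perf_x(X)$. This gives (2).

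Finally, $\ta(W)=\lambda$ by \cite{Mus}, and adding $q_m$ adds $m/2$ by \cite{Sai}. The locus where the minimum is attained is closed, lies in $z=0$, and is stable under scaling the fibres of $E^\vee$.
\end{proof}

We need the following results on a complex hypersurface $H$ and an integer $k\geq0$. Let $\pi\colon\tH\to H$ be a resolution which is an isomorphism over the smooth locus and whose reduced exceptional divisor $D$ has simple normal crossings. Let $\uO^p_H$ be the graded pieces of the Du Bois complex.
\begin{enumerate}
\item[(a)] If $\ta(H)>k+1$, then $\Omega^p_H\to R\pi_*\Omega^p_{\tH}(\log D)$ is an isomorphism for $p\leq k$ \cite[Theorem E]{MP}.
\item[(b)] The maps $\Omega_H^p\to\uO^p_H$ are isomorphisms near a point $o$ for all $p\leq k$ if and only if $\ta_o(H)\geq k+1$ \cite{MOPW,JKSY}.
\item[(c)] If $\ta(H)\geq k$, then $\mathcal{E}xt^i(\uO^k_H,\omega_H)\to\mathcal{E}xt^i(\Omega^k_H,\omega_H)$ is injective for all $i$ \cite[Theorem A]{MP}.
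\item[(d)] If $\ta(H)>k$, then the singular locus has codimension at least $2k$ in $H$ \cite{MOPW}. Hence for $p\leq k$ the Koszul complex $\bigwedge^p\LL_H$, where $\LL_H$ is the cotangent complex, is a locally free resolution of $\Omega^p_H$ of length $p$.
\end{enumerate}

Let $H\to Y$ be any quasi-projective variety over a field of characteristic zero with rational singularities. The $cdh$-fibrant version of $\HH(H;L)=\bigoplus_pR\Gamma(H,\bigwedge^p\LL_H\otimes L)[p]$ is
$$
\HH^{cdh}(H;L)=\bigoplus\nolimits_pR\Gamma(H,\uO^p_H\otimes L)[p]
$$
\cite{CHW}. In these formulas all differentials are taken over $\Q$. Put
$$
\mathbf{K}(H;L)=\Cone\big(\HH(H;L)\to\HH^{cdh}(H;L)\big).
$$
Since $R\pi_*\cO_{\tH}=\cO_H$, the composite $\Perf(H)\xrightarrow{\pi^*}\Perf(\tH)\xrightarrow{\pi_*}\Sg(H)$ is zero. So $\HH^{cdh}(H;L)\to\HH(\tH;L)\to\HH(\Sg(H);L)$ descends to a map
$$
\rho\colon\mathbf{K}(H;L)\to\HH(\Sg(H);L).
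$$
It is compatible with the boundary maps to $\HH(H;L)[1]$, and for $L=\cO$ it commutes with Connes' operator $B$. The same construction works with supports in a closed subset $Z\subset H$.

\begin{prop}\label{prop-trace}
In this situation, suppose given a $Y$-linear equivalence $\Sg_Z(H)\simeq\cT\otimes\Lambda$. Let $j\geq0$, and let $\xi$ be a class of homological degree $1$ in $\mathbf{K}_Z(H;L)\otimes\HH(\cD_j)$. Then every $d\theta$-coefficient of
$$
\rho(\xi)\in\HH_1(\cT\otimes\cD_j\otimes\Lambda;L)
$$
is the trace of a map $\mu\colon M\to M\otimes L[i]$, for some object $M\in\cT\otimes\cD_j$ and some integer $i$.
\end{prop}

The proof is in Appendix \ref{app}. The next three lemmas lead to the upper bound.

\begin{lemma}\label{lem-class}
Let $H$ be a quasi-projective variety of dimension $h$ over $\Q$, cut out by one function in a smooth variety, with $\omega_H\cong L^{-1}$. Let $\pi\colon\tH\to H$ be a resolution which is an isomorphism outside a closed set whose reduced preimage $D$ is a simple normal crossing divisor. Suppose that $\bigwedge^p\LL_H\to R\pi_*\Omega^p_{\tH}(\log D)$ is an isomorphism for $p\leq k$. Then $\rho$ sends some class of degree $h-2k$ in $\mathbf{K}(H;L)$ to a nondegenerate class.
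\end{lemma}

\begin{proof}
Powers of the universal Atiyah class give maps $\mathrm{at}^k\colon\cA_H\to\bigwedge^k\LL_H[k]$. They are functorial in $H$, and on smooth varieties they are the Hochschild--Kostant--Rosenberg projections up to nonzero scalars \cite{BuF}. The equation of $H$ gives a map $\epsilon\colon\LL_H\to\cO_H[1]$. The composite
$$
u=\epsilon\circ\mathrm{at}\in\Hom(\cA_H,\cO_H[2])=\Ext^2_{H\times H}(\Delta_*\cO_H,\Delta_*\cO_H)
$$
is the Eisenbud operator. Its cone on $K\in D^b(H)$ is a shift of the restriction to $H$ of the pushforward of $K$ to the ambient variety \cite{KM}, so $u$ is invertible on $\Sg(H)$.

By \eqref{eq-BM}, $u^k$ is a class in $\HH_{h-2k}(D^b(H);L)$. Its image in $\HH(\Sg(H);L)$ is obtained by applying the quotient functor to both sides of the bimodule map, so that image is nondegenerate. Up to a nonzero scalar, $u^k=\epsilon^k\circ\mathrm{at}^k$ with $\epsilon^k\colon\bigwedge^k\LL_H\to\cO_H[k]$. The hypothesis and duality turn $\epsilon^k$ into a class
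$$
\kappa\in\Hom\big(\Omega^k_{\tH}(\log D),\,\omega_{\tH}\otimes L[k]\big)=H^k\big(\tH,\Omega^{h-k}_{\tH}(\log D)(-D)\otimes L\big).
$$
By functoriality of $\mathrm{at}^k$, the class $u^k$ is a nonzero multiple of the pushforward of $\kappa\circ\mathrm{at}^k\in\HH(D^b(\tH);L)$.

It remains to rewrite this last class in terms of forms. The identification $\Perf(\tH)=D^b(\tH)$ makes $R\mathcal{H}om(\cA_{\tH},\omega^\bullet_{\tH})$ a free module of rank one over $\cA_{\tH}=\bigoplus\Omega^p_{\tH}[p]$. The projection to top forms is also a free generator, because the wedge pairing is perfect. The two generators differ by a unit in $\bigoplus H^p(\Omega^p_{\tH})$, which is the Todd class \cite{Mar}. So $\kappa\circ\mathrm{at}^k$ corresponds to $\kappa$ times a unit, and all its components come from the cohomology of the sheaves $\Omega^p_{\tH}(\log D)(-D)\otimes L$. The natural map $R\pi_*\Omega^p_{\tH}(\log D)(-D)\to R\pi_*\Omega^p_{\tH}$ factors through $\uO^p_H$ \cite{Ste}. Hence the class lifts to $\HH^{cdh}(H;L)$, and the image of a lift in $\mathbf{K}(H;L)$ is as required.
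\end{proof}

\begin{lemma}\label{lem-ghost}
Let $\cT$ be a smooth $Y$-linear category and $j\geq1$. Suppose there are an object $M\in\cT\otimes\cD_j$, a map $\mu\colon M\to M\otimes L[i]$ and a homogeneous linear functional $\ell$ on $\HH_*(\cD_j)$ such that $(1\otimes\ell)\tr\mu$ is nondegenerate. Then there is $G\in\cT$ such that every composite of $j$ $G$-ghosts in $\Ind(\cT\otimes\C)$ is zero.
\end{lemma}

\begin{proof}
Let $P=\Q[y_1,\dots,y_j]$, and let $\overline M\in\cT$ be the object underlying $M$, with its action of $P$. Define continuous functors between $\Ind\cT$ and $\Ind\cD_j\subset D(P)$ by
$$
\Phi(K)=\RHom(\overline M,K)[-j],\qquad\Psi(V)=\overline M\otimes_PV .
$$
By definition, $\tr\mu$ is the image of $\mu$ under the map on Hochschild homology induced by the evaluation map from the bimodule $M^\vee\boxtimes M$ to the diagonal of $\cT\otimes\cD_j$. We compute this Hochschild homology in the variable $\cD_j$ first. Then $M^\vee\boxtimes M$ becomes $\Psi\Phi$, and the diagonal becomes $\mathrm{id}_\cT\otimes\HH(\cD_j)$. Composing with $\ell$, we obtain a natural transformation from $\Psi\Phi$ to a shift of the identity, and $(1\otimes\ell)\tr\mu$ comes from $\HH(\cT;\Psi\Phi\otimes L)$. So an isomorphism from $\cT^!$ to a shift of $L$ factors through a shift of $\Psi\Phi\otimes L$. Hence the identity functor is a retract of a shift of $\Psi\Phi$. This persists after tensoring with $\C$, so every map killed by $\Phi$ is zero.

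Choose $a$ such that $y_1^a$ acts as zero on $M$. Let $G$ be the direct sum of the cones of $y_1^b\colon\overline M\to\overline M$ for $1\leq b\leq a$. For any $K\in\Ind(\cT\otimes\C)$, the cohomology of $\Phi(K)$ is killed by $y_1^a$. Therefore, in $D(\C[y_1])$, the complex $\Phi(K)$ is a direct sum of shifts of the modules $\C[y_1]/y_1^b$ with $b\leq a$. The functor $\RHom(\C[y_1]/y_1^b,\Phi(-))$ is corepresented by a shift of a summand of $G$. So if $f$ is a $G$-ghost, then $\Phi(f)$ is zero in $D(\C[y_1])$.

Finally, the Koszul resolution in the variables $y_2,\dots,y_j$ builds any complex of $\C[y_1,\dots,y_j]$-modules from $j$ complexes induced from $\C[y_1]$. A map which is zero in $D(\C[y_1])$ kills all maps out of induced complexes. By the ghost lemma, a composite of $j$ such maps is zero.
\end{proof}

Proposition \ref{prop-trace} forces us to work over $\Q$. The next lemma recovers the dimensions lost by spreading out.

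\begin{lemma}\label{lem-spread}
Let $S$ be a smooth affine $\Q$-variety of dimension $e$, let $\cX\to S$ be flat and quasi-projective, and let $X$ be its fibre over a dominant map $\Spec\C\to S$. Let $G\in D^b(\cX)$, and suppose that every composite of $r+e$ $G$-ghosts in $\Ind(D^b(\cX)\otimes\C)$ is zero. Then $D^b(X)=\langle G|_X\rangle_r$.
\end{lemma}

\begin{proof}
Put $\cT=D^b(\cX)$, so that $D^b(X)=\cT\otimes_{\cO(S)}\C$. Let $A\cong\C[[s_1,\dots,s_e]]$ be the completion of $\cO(S)\otimes\C$ at the kernel of the multiplication map to $\C$. Since $\C$ is formally smooth over the function field of $S$, the map $\cO(S)\to A$ extends to a ring map $\sigma\colon\C\to A$ lifting the identity of $\C$. Base change along $\sigma$ is a functor $K\mapsto\widetilde K$ from $\Ind D^b(X)$ to $\Ind(\cT\otimes_{\cO(S)}A)$.

For $N\in D(A)$ we regard $\widetilde K\otimes_AN$ as an object of $\Ind(\cT\otimes\C)$. We have
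\begin{equation}\label{eq-flat}
\RHom(G,\widetilde K\otimes_AN)=\RHom(G|_X,K)\otimes_{\C,\sigma}N .
\end{equation}
Take for $N$ the residue field, and choose a basis $\beta_1,\dots,\beta_e$ of $\Ext^1_A(N,N)$. By \eqref{eq-flat} each $1\otimes\beta_i$ is a $G$-ghost, and so is $\widetilde f\otimes1$ for every $G|_X$-ghost $f$.

Let $\varphi\colon K\to K'$ be a composite of $r$ $G|_X$-ghosts, with $K$ coherent. By hypothesis, $\widetilde\varphi\otimes\beta_1\cdots\beta_e=0$ in $\Ind(\cT\otimes\C)$. Restriction along $\cO(S)\otimes\C\to A$ is fully faithful on objects which are torsion for the maximal ideal. Since $K$ is compact, we get
$$
\Hom^*(\widetilde K\otimes_AN,\widetilde K'\otimes_AN)=\Hom^*(K,K')\otimes_\C\Ext^*_A(N,N).
$$
As $\beta_1\cdots\beta_e\neq0$, it follows that $\varphi=0$.

Apply this to a sequence $K\to K_1\to\cdots\to K_r$ of $G|_X$-ghosts whose cones are direct sums of shifts of $G|_X$. Then $K$ is a summand of an object built from $r$ such sums. By compactness, $K\in\langle G|_X\rangle_r$ \cite[Proposition 2.2.4]{BvdB}.
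\end{proof}

\begin{thm}\label{thm-upper}
Let $X$ be the nonempty zero scheme of a regular section of a vector bundle of rank $c\geq1$ on a smooth connected complex quasi-projective variety $Y$. Then
$$\Rdim X\leq\dim X+2\big(c-\lct(Y,X)\big).$$
\end{thm}

\begin{proof}
Choose $m,k\geq0$ with $\lceil2\lambda\rceil-1+m=2k+2$. Put $H=H_m$ and $h=\dim H$. By Lemma \ref{lem-H}, $\ta(H)>k+1$. Also
$$
h-2k-1=d+2c-\lceil2\lambda\rceil+1=\lfloor\gamma\rfloor+1\geq1 .
$$

Spread out $Y$, $E$, $s$ and a resolution of $H$ over a smooth affine $\Q$-variety $S$ of dimension $e$, with $\Spec\C\to S$ dominant. We obtain families $\cX$, $\cH$ and $\pi\colon\widetilde{\cH}\to\cH$. By (a) and (d) we may shrink $S$ so that these are flat, $\widetilde{\cH}$ is smooth over $S$ with relative simple normal crossing divisor $D$, and the maps
$$
\textstyle\bigwedge^p\LL_{\cH/S}\to R\pi_*\Omega^p_{\widetilde{\cH}/S}(\log D),\qquad p\leq k,
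$$
are isomorphisms. Filtering by powers of $\Omega^1_S$ gives the same statement for differentials over $\Q$.

Put $\cT=D^b(\cX)$ and $j=h+e-2k-1$, and let $L$ be the line bundle on the spread out $Y$ which pulls back to $\omega_\cX^{-1}$ and $\omega_\cH^{-1}$. Lemmas \ref{lem-H} and \ref{lem-class} give a class $z\in\mathbf{K}(\cH;L)$ of degree $j+1$ such that $\rho(z)\in\HH_{j+1}(\cT\otimes\Lambda;L)$ is nondegenerate.

We claim that one of the $d\theta$-coefficients $a_i$ of $\rho(z)$ is nondegenerate. The bimodule $\Lambda^!$ is free of rank one as a left module, and evaluating a map out of $\Lambda^!$ on the generator extracts the $d\theta$-part of a Hochschild class. By \eqref{eq-BM}, $\cT^!$ is a shift of $L$, and $\HH_*(\cT;L)$ is a shift of the ring $\mathsf{E}^*=\Ext^*_{\cX\times\cX}(\Delta_*\cO,\Delta_*\cO)$. Regard the isomorphism $\rho(z)$ as a map of $\cT$-bimodules and left $\Lambda$-modules. It is then the homogeneous unit $\sum a_i\theta^{i-1}$ of $\mathsf{E}^*\otimes\Lambda$. Since $\mathsf{E}^*$ vanishes in negative degrees, we can project this unit to $\mathsf{E}^0\otimes\Lambda$, where a homogeneous element has only one term. So some $a=a_i$ is a unit of $\mathsf{E}^0$, which proves the claim.

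Choose a nonzero class $\eta\in H^j_0(\mathbf{A}^j,\cO)\subset\HH_{-j}(\cD_j)$ and a functional $\ell$ with $\ell(\eta)=1$. Proposition \ref{prop-trace}, applied to $\xi=z\otimes\eta$, writes $a\otimes\eta$ as a trace. By Lemma \ref{lem-ghost} there is $G\in\cT$ for which composites of $j$ ghosts vanish. By Lemma \ref{lem-spread}, $D^b(X)=\langle G|_X\rangle_{j-e}$, and $j-e=\lfloor\gamma\rfloor+1$.
\end{proof}

We turn to the lower bound. Here $L=\cO$, and $F\subset\C$ denotes a finitely generated subfield.

\begin{lemma}\label{lem-nonzero}
Let $H$ be a quasi-projective hypersurface of dimension $h$ over $F$, let $o$ be a rational point, and let $k\geq1$. Suppose that $k<\ta(H_\C)=\ta_o(H_\C)<k+1$. Then for some $w\geq h-2k-1$ there is a class $z$ of degree $-w$ in $\mathbf{K}_o(H)$ such that $\rho(z)$ has nonzero image in $\HH_{-w}(\Sg_o(H)/F)$.
\end{lemma}

\begin{proof}
Statements (b), (c) and (d) descend to $F$. Let $C^p$ be the cone of $\bigwedge^p\LL_{H/F}\to\uO^p_{H/F}$. By (b) and (d), $C^p=0$ for $p<k$, while $C^k$ is nonzero at $o$. So the injection in (c) fails to be surjective at $o$ for some $i$, and $i\leq k$ by (d). By local duality,
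$$
H^{h-i}_o(\Omega^k_{H/F})\to H^{h-i}_o(\uO^k_{H/F})
$$
is not injective. Choose $z\in H^{h-i-1}_o(C^k)$ with nonzero boundary in $H^{h-i}_o(\Omega^k_{H/F})$, and put $w=h-i-k-1$.

The analogue of $C^k$ for differentials over $\Q$ has a filtration with graded pieces $C^{k-a}\otimes_F\Omega^a_{F/\Q}$, so it equals $C^k$. Thus $z$ is a class of degree $-w$ in $\mathbf{K}_o(H)$. The image of $\rho(z)$ in Hochschild homology over $F$ is nonzero, because its boundary in $\HH(\Perf_o(H)/F)$ is nonzero.
\end{proof}

\begin{lemma}\label{lem-KS}
Let $X_0$ be a quasi-projective $F$-scheme with a rational point $x$, and put $X=(X_0)_\C$. Let $\mu\colon M\to M[i]$ be a map in $\Perf_x(X)$. Suppose that the image of $\tr\mu$ in
$$
\HH_*(\Perf_x(X)/F)=\HH_*(\Perf_x(X_0)/F)\otimes_F\Omega^\bullet_{\C/F}
$$
has a nonzero component of form degree $w$. Then $M\notin\langle G\rangle_w$ for every $G\in D^b(X)$ defined over $F$.
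\end{lemma}

\begin{proof}
An $F$-derivation $\partial$ of $\C$ is a class in $\HH^1(\C/F)$. It acts on $D^b(X)=D^b(X_0)\otimes_F\C$ by a natural transformation $\mathrm{id}\to\mathrm{id}[1]$, the Kodaira--Spencer map. This vanishes on $G$, so by naturality it is a $G$-ghost on every object.

On Hochschild homology $\partial$ acts by contraction of forms, and the trace map is linear over Hochschild cohomology. Choose derivations $\partial_1,\dots,\partial_w$ whose successive contractions do not kill the given component. Then $\tr(\partial_1\cdots\partial_w\circ\mu)\neq0$. So a composite of $w$ $G$-ghosts out of $M$ is nonzero, and the ghost lemma applies.
\end{proof}

\begin{thm}\label{thm-lower}
Under the hypotheses of Theorem \ref{thm-upper},
$$\Rdim X\geq\dim X+2\big(c-\lct(Y,X)\big)-1.$$
\end{thm}

\begin{proof}
Choose $m\geq0$ and $k\geq1$ with $\lfloor2\lambda\rfloor+1+m=2k+2$. Put $H=H_m$ and $h=\dim H$. Then
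$$
k<\ta(H)<k+1,\qquad h-2k-1=\lceil\gamma\rceil-1 .
$$
In particular $H$ has rational singularities. Let $o=(x,0,0)$ be a point where $\ta$ is minimal.

Fix $G\in D^b(X)$. Choose $F$ so that $Y$, $E$, $s$, $x$ and $G$ are defined over $F$, and let $X_0$ and $H^0$ be the resulting models of $X$ and $H$. Let $w\geq\lceil\gamma\rceil-1$ and $z\in\mathbf{K}_o(H^0)$ be given by Lemma \ref{lem-nonzero}. It suffices to show that $\langle G\rangle_w\neq D^b(X)$. If $w\leq d$, this follows from $\Rdim X\geq d$. So assume $w>d$.

By Lemma \ref{lem-H}(2), the image of $\rho(z)$ in Hochschild homology over $F$ has the form
$$
\sum_ib_i\,\theta^i+\sum_ia_i\,\theta^{i-1}d\theta\ \neq\ 0,\qquad a_i,b_i\in\HH_*(\Perf_x(X_0)/F).
$$
Local cohomology on $X_0$ vanishes above degree $d$, so these Hochschild groups vanish below degree $-d$. Hence $b_0=0$.

Choose $t_1,t_2,\ldots\in\C$ algebraically independent over $F$, and define a class of degree $1$ in $\mathbf{K}_o(H)$ by
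$$
\xi=\begin{cases}z\cdot dt_1\cdots dt_{w+1}&\text{if some }a_i\neq0,\\ Bz\cdot dt_1\cdots dt_w&\text{if all }a_i=0.\end{cases}
$$
In the first case, $\rho(\xi)$ has a $d\theta$-coefficient whose image over $F$ is $\pm a_i\,dt_1\cdots dt_{w+1}\neq0$. In the second case, $b_i\neq0$ for some $i\neq0$. Since $B(\theta^i)=i\theta^{i-1}d\theta$, the class $\rho(\xi)$ then has a $d\theta$-coefficient whose image over $F$ is $\pm ib_i\,dt_1\cdots dt_w\neq0$.

By Proposition \ref{prop-trace} with $j=0$, this coefficient is the trace of a map $M\to M[i']$ in $\Perf_x(X)$. In both cases Lemma \ref{lem-KS} gives $M\notin\langle G\rangle_w$.
\end{proof}

\begin{remark}
Here are some cases of the formula.
\begin{enumerate}
\item[(1)] A curve on a smooth quasi-projective surface has Rouquier dimension $1$ if $\lambda>\frac12$ and $2$ if $\lambda<\frac12$.
\item[(2)] The cone in $\mathbf{A}^n$ over a smooth hypersurface of degree $a$ has $\lambda=\min(1,n/a)$. Its Rouquier dimension is $n-1$ if $a<2n$ and $n$ if $a>2n$.
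\item[(3)] An Artinian complete intersection of $c$ forms of degree $a$ in $c$ variables has $\lambda=c/a$. Its Rouquier dimension is $\lfloor2c-2c/a\rfloor$ whenever $a\nmid2c$. For example, $\Spec\C[x]/(x^5)$ has Rouquier dimension $1$, while its square has Rouquier dimension $3$.
\end{enumerate}
\end{remark}

\begin{remark}
When $2\lambda$ is an integer, one can choose $m$ so that $\ta(H)=k+1$. Then $\Omega^k_H\to\uO^k_H$ is an isomorphism, so the class which would give the bound $\Rdim X\geq\gamma$ is absent from $\mathbf{K}(H)$. This is why the method leaves two possible values in that case.
\end{remark}

\begin{appendices}

\section{Traces of Nilpotent Endomorphisms}\label{app}

For a $Y$-linear category $\cC$ put $\cC[L]=\cC\otimes_Y\Perf(\Spec_Y\mathrm{Sym}\,L)$. For a localizing invariant $\mathsf{F}$, let $N\mathsf{F}(\cC)$ be the fibre of the map $\mathsf{F}(\cC[L])\to\mathsf{F}(\cC)$ given by the zero section. This is again a localizing invariant of $Y$-linear categories. We use it for nonconnective $K$-theory and for negative cyclic homology $HN$, which are related by the Chern character $K\to HN$ lifting the Dennis trace.

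The mixed complex $\HH(\cC[L])$ is graded by powers of $L$. As for any tensor algebra, the part of weight one is the free mixed complex on $\HH(\cC;L)$. The negative cyclic homology of that part is $\HH(\cC;L)[1]$, which is therefore a natural direct summand of $NHN(\cC)$. Projecting to it gives a map of localizing invariants
$$
\tau\colon NK(\cC)\to\HH(\cC;L)[1].
$$

\begin{lemma}\label{lem-nil}
Every class in $\tau(NK_1(\cC))\subset\HH_0(\cC;L)$ is the trace of a map $M\to M\otimes L$ in $\cC$.
\end{lemma}

\begin{proof}
This is the usual argument for the fundamental theorem; compare \cite[\S6]{TT}. Compactify $\Spec_Y\mathrm{Sym}\,L$ to a $\mathbf{P}^1$-bundle. The objects supported on the section at infinity are the pairs $(M,\nu)$ with $M\in\cC$ and $\nu\colon M\to M\otimes L$ nilpotent. By the projective bundle formula, the boundary map $\partial$ of the localization sequence is injective on $NK_1(\cC)$. Moreover, every class in its image has the form $[M,\nu]$ with $[M]=0$ in $K_0(\cC)$.

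For such a pair, $1-\nu$ is an automorphism of $M\otimes\mathrm{Sym}\,L$, and
$$\partial[1-\nu]=\pm([M,\nu]-[M,0])=\pm[M,\nu].$$
So every element of $NK_1(\cC)$ is $\pm[1-\nu]$ for some $\nu$. The Dennis trace of an automorphism $g$ is the class of $g^{-1}\otimes g$. For $g=1-\nu$ its weight one part gives $\tau[1-\nu]=\pm\tr\nu$.
\end{proof}

\begin{lemma}\label{lem-res}
Every $d\theta$-coefficient of a class in $\tau(NK_2(\cC\otimes\Lambda))$ is the trace of a map $M\to M\otimes L[i]$ in $\cC$.
\end{lemma}

\begin{proof}
Let $R=\Q\langle\theta\rangle$, and let $\mathcal{N}\subset\Perf R$ be the thick subcategory generated by $\Q$. Then $\mathcal{N}\to\Perf R\to\Perf\Lambda$ is a localization sequence. We have $\HH(\mathcal{N})=\HH(R;\Lambda/R)[-1]$, and the boundary map $\partial$ in Hochschild homology is induced by $\Lambda\to\Lambda/R$.

Let $\kappa\in NK_2(\cC\otimes\Lambda)$. Applying Lemma \ref{lem-nil} to $\partial\kappa\in NK_1(\cC\otimes\mathcal{N})$, we get
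$$\partial\tau(\kappa)=\pm\tau(\partial\kappa)=\tr\nu$$
for some $\nu\colon M\to M\otimes L$ in $\cC\otimes\mathcal{N}$. Let $\overline M\in\cC$ be the underlying object, on which $\theta$ acts nilpotently.

For any $R$-bimodule $N$, the complex $\HH(R;N)$ is the cone of $[\theta,-]\colon N\,d\theta\to N$, and the projection to $N\,d\theta$ is natural in $N$. Apply this naturality to the evaluation map on $M^\vee\boxtimes M$. The dual of $M$ over $R$ is a shift of the dual of $\overline M$, and evaluation sends $\phi\boxtimes v$ to $\sum_{i\geq0}\pm\phi(\theta^iv)\,\theta^{-i-1}$. So the $d\theta$-part of $\tr\nu$ is
$$
\sum_{i\geq0}\pm\tr\big(\theta^i\nu\mid\overline M\big)\,\theta^{-i-1}d\theta .
$$
This proves the lemma for the coefficients of $\theta^{-i-1}d\theta$ with $i\geq0$. Replacing $\theta$ by $\theta^{-1}$ handles the others.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-trace}]
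Choose a cubical hyperresolution $\{H_\alpha\}$ of $H$ which starts from $\pi\colon\tH\to H$. For a localizing invariant $\mathsf{F}$ of $Y$-linear categories, put
$$
\mathsf{F}^{c}=\Cone\Big(\mathsf{F}(\Perf_Z(H)\otimes\cD_j)\to\lim_\alpha\mathsf{F}(\Perf_Z(H_\alpha)\otimes\cD_j)\Big),
$$
where the supports on $H_\alpha$ are the preimages of $Z$. The limit maps to $\mathsf{F}(\Perf_Z(\tH)\otimes\cD_j)$, and $\pi_*\pi^*$ is zero as a functor to $\Sg_Z(H)$. We obtain a map
$$
\rho_{\mathsf{F}}\colon\mathsf{F}^{c}\to\mathsf{F}(\Sg_Z(H)\otimes\cD_j),
$$
natural in $\mathsf{F}$. For $\mathsf{F}=\HH(-;L)$ the source is $\mathbf{K}_Z(H;L)\otimes\HH(\cD_j)$ and the map is $\rho$.

The fibre of $K\to HN$ satisfies $cdh$-descent on schemes of finite type over a field of characteristic zero \cite[Theorem 4.6]{CHSW}. Apply this to the hyperresolution, pulled back to $H\times\mathbf{A}^j$, to the total space of $L^{-1}$ over it, and to the open complements of the supports in both. It follows that
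$$NK^{c}\to NHN^{c}$$
is an equivalence. Since $\HH(-;L)[1]$ is a natural summand of $NHN$, the map $\tau\colon NK^{c}\to\HH(-;L)^{c}[1]$ is surjective on homotopy groups. So $\xi=\tau(\kappa)$ for some $\kappa\in\pi_2NK^{c}$. By naturality,
$$
\rho(\xi)=\tau(\rho_{NK}(\kappa)),\qquad\rho_{NK}(\kappa)\in NK_2(\cT\otimes\cD_j\otimes\Lambda).
$$
Now apply Lemma \ref{lem-res} with $\cC=\cT\otimes\cD_j$.
\end{proof}

\end{appendices}

\begin{thebibliography}{MOPW23}

\bibitem[BD19]{BD} C.~Brav and T.~Dyckerhoff. Relative Calabi--Yau structures. \emph{Compos. Math.} 155 (2019).

\bibitem[BF08]{BuF} R.-O.~Buchweitz and H.~Flenner. The global decomposition theorem for Hochschild (co-)homology of singular spaces via the Atiyah--Chern character. \emph{Adv. Math.} 217 (2008).

\bibitem[BFK12]{BFK} M.~Ballard, D.~Favero and L.~Katzarkov. Orlov spectra: bounds and gaps. \emph{Invent. Math.} 189 (2012).

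\bibitem[BIKO10]{BIKO} P.~A.~Bergh, S.~Iyengar, H.~Krause and S.~Oppermann. Dimensions of triangulated categories via Koszul objects. \emph{Math. Z.} 265 (2010).

\bibitem[BN13]{BZN} D.~Ben-Zvi and D.~Nadler. Nonlinear traces. arXiv:1305.7175.

\bibitem[BvdB03]{BvdB} A.~Bondal and M.~Van den Bergh. Generators and representability of functors in commutative and noncommutative geometry. \emph{Mosc. Math. J.} 3 (2003).

\bibitem[CHSW08]{CHSW} G.~Corti\~nas, C.~Haesemeyer, M.~Schlichting and C.~Weibel. Cyclic homology, cdh-cohomology and negative $K$-theory. \emph{Ann. of Math.} 167 (2008).

\bibitem[CHW08]{CHW} G.~Corti\~nas, C.~Haesemeyer and C.~Weibel. $K$-regularity, cdh-fibrant Hochschild homology, and a conjecture of Vorst. \emph{J. Amer. Math. Soc.} 21 (2008).

\bibitem[CHWW10]{CHWW} G.~Corti\~nas, C.~Haesemeyer, M.~Walker and C.~Weibel. Bass' $NK$ groups and cdh-fibrant Hochschild homology. \emph{Invent. Math.} 181 (2010).

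\bibitem[DT12]{DT} H.~Dao and R.~Takahashi. Upper bounds for dimensions of singularity categories. arXiv:1203.1683.

\bibitem[FH23]{FH} D.~Favero and J.~Huang. Rouquier dimension is Krull dimension for normal toric varieties. \emph{Eur. J. Math.} 9 (2023).

\bibitem[Gai13]{Gai} D.~Gaitsgory. Ind-coherent sheaves. \emph{Mosc. Math. J.} 13 (2013).

\bibitem[Glu26]{Glu} Rouquier dimension of gluings of curve-like categories. Preprint, arXiv:2612.20281.

\bibitem[HHL24]{HHL} A.~Hanlon, J.~Hicks and O.~Lazarev. Resolutions of toric subvarieties by line bundles and applications. \emph{Forum Math. Pi} 12 (2024).

\bibitem[IKP11]{IKP} A.~Iliev, L.~Katzarkov and V.~Przyjalkowski. Double solids, categories and non-rationality. arXiv:1102.2130.

\bibitem[Isi13]{Isik} M.~U.~Isik. Equivalence of the derived category of a variety with a singularity category. \emph{Int. Math. Res. Not.} (2013).

\bibitem[JKSY22]{JKSY} S.-J.~Jung, I.-K.~Kim, M.~Saito and Y.~Yoon. Higher Du Bois singularities of hypersurfaces. \emph{Proc. Lond. Math. Soc.} 125 (2022).

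\bibitem[KM09]{KM} A.~Kuznetsov and D.~Markushevich. Symplectic structures on moduli spaces of sheaves via the Atiyah class. \emph{J. Geom. Phys.} 59 (2009).

\bibitem[LO24]{LO} P.~Lank and N.~Olander. Approximation by perfect complexes detects Rouquier dimension. arXiv:2401.10146.

\bibitem[Mar09]{Mar} N.~Markarian. The Atiyah class, Hochschild cohomology and the Riemann--Roch theorem. \emph{J. Lond. Math. Soc.} 79 (2009).

\bibitem[Mif26]{Mif} Y.~Mifune. A lower bound for the Rouquier dimension of derived categories over commutative rings. arXiv:2606.31246.

\bibitem[MOPW23]{MOPW} M.~Musta\c{t}\u{a}, S.~Olano, M.~Popa and J.~Witaszek. The Du Bois complex of a hypersurface and the minimal exponent. \emph{Duke Math. J.} 172 (2023).

\bibitem[MP22]{MP} M.~Musta\c{t}\u{a} and M.~Popa. On $k$-rational and $k$-Du Bois local complete intersections. arXiv:2207.08743.

\bibitem[Mus22]{Mus} M.~Musta\c{t}\u{a}. Bernstein--Sato polynomials for general ideals vs.\ principal ideals. \emph{Proc. Amer. Math. Soc.} 150 (2022).

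\bibitem[Ola21]{Ola} N.~Olander. The Rouquier dimension of quasi-affine schemes. Preprint, 2021.

\bibitem[Opp09]{Opp} S.~Oppermann. Lower bounds for Auslander's representation dimension. \emph{Duke Math. J.} 148 (2009).

\bibitem[Orl09]{Orl09} D.~Orlov. Remarks on generators and dimensions of triangulated categories. \emph{Mosc. Math. J.} 9 (2009).

\bibitem[Orl11]{Orl11} D.~Orlov. Formal completions and idempotent completions of triangulated categories of singularities. \emph{Adv. Math.} 226 (2011).

\bibitem[Pre11]{Pre} A.~Preygel. Thom--Sebastiani and duality for matrix factorizations. arXiv:1101.5834.

\bibitem[Rou08]{Rou} R.~Rouquier. Dimensions of triangulated categories. \emph{J. K-Theory} 1 (2008).

\bibitem[Sai94]{Sai} M.~Saito. On microlocal $b$-function. \emph{Bull. Soc. Math. France} 122 (1994).

\bibitem[Shi12]{Shi} I.~Shipman. A geometric approach to Orlov's theorem. \emph{Compos. Math.} 148 (2012).

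\bibitem[Ste85]{Ste} J.~Steenbrink. Vanishing theorems on singular spaces. \emph{Ast\'erisque} 130 (1985).

\bibitem[TT90]{TT} R.~Thomason and T.~Trobaugh. Higher algebraic $K$-theory of schemes and of derived categories. In \emph{The Grothendieck Festschrift III}, Birkh\"auser, 1990.

\end{thebibliography}

\end{document}
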